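\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{microtype}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\LE}{\operatorname{LE}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}

\title[Localization in the planar mirror model]{Localization in the Planar Lorentz Mirror Model at Densities at Least $2/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Light rays on $\Z^2$ reflected by independent random mirrors of density $p$ are conjectured to be periodic for every $p>0$. This is classical for $p=1$. We prove it for every $p\in[2/3,1)$, which includes the model where the three states of a vertex are equally likely. The main estimate is that an annulus of size $L$ is crossed $O(\log L)$ times on average, the order predicted in the physics literature.
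\end{abstract}
\maketitle

\section{Introduction}

For $p\in(0,1]$, pair the four edges at each vertex of $\Z^2$, independently over the vertices, according to the law
\begin{equation}\label{eq:law}
\PP(NS,EW)=1-p,\qquad \PP(NE,SW)=\PP(NW,SE)=p/2 .
\end{equation}
The last two states are the two diagonal mirrors. Following the pairings splits the edges into \textit{trajectories}, each a finite loop or a bi-infinite path. This is the Lorentz mirror model. We prove that it is \textit{localized} when the density of mirrors is at least $2/3$.

\begin{theorem}\label{thm:main}
For every $p\in[2/3,1)$, almost surely all trajectories are finite.
\end{theorem}

The proof rests on a bound for transport. Let $|\cdot|$ be the sup norm and $B(z,L)=\{x\in\Z^2:|x-z|\le L\}$. Let $N(z,L)$ be the number of trajectory segments that go from $B(z,L)$ to the complement of $B(z,2L)$ and have all their intermediate vertices in the annulus between. For a directed edge $e$, let $(e_t)_{t\in\Z}$ be the trajectory with $e_0=e$. The position of an edge is that of its tail.

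\begin{theorem}\label{thm:log}
For every $p\in[2/3,1)$ there is $C$ such that for all integers $L\ge2$ and $t\ge1$,
\begin{equation}\label{eq:log}
\E N(0,L)\le C\log L
\end{equation}
and
\begin{equation}\label{eq:disp}
\PP\Big(\max_{0\le s\le t}|e_s-e_0|>L\Big)\le \frac{Ct\log L}{L^2}.
\end{equation}
\end{theorem}

We do not settle the range $p<2/3$. Remark~\ref{rem:range} says what our arguments give there.

\subsection{Background and Related Work}
The model is due to Ruijgrok and Cohen \cite{RC}. When $p=1$ the trajectories are boundaries of critical percolation clusters, and hence finite \cite{BT}. The conjecture that they are finite for all $p>0$ is discussed in \cite[\S13.3]{G} and supported by simulations \cite{KrS,NSSO,GH}. Zerner's recent paper \cite{Z} records it as a conjecture for every $p<1$. One difficulty is that no FKG inequality is known. Another is that the model is nowhere subcritical: Kozma and Sidoravicius \cite{KS} showed that light from the origin reaches distance $L$ with probability at least $1/(2L+1)$. Nahum, Serna, Somoza and Ortu\~no \cite{NSSO} predict that this probability decays only logarithmically, and that the number of crossings grows like $\log L$.

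Quas \cite{Q} studied the number and geometry of infinite trajectories, and showed that the two halves of one would meet infinitely often. On cylinders of even circumference $n$, Li \cite{Li} proved localization at scale $n^{10}$ by a switching argument, and Ryan \cite{R} treated $p=O(1/n)$. For the related Manhattan pinball, planar localization is known slightly beyond the range covered by percolation \cite{Li2}. For $d\ge4$ and small $p$, diffusion on long time scales is proved in \cite{EGH}.

Our starting point is the uncrossing argument that Drogin and Hern\'andez \cite{DH} use for one dimensional random permutations. One reconnects two strands where they meet and compares probabilities by counting preimages. They observe that the loss in their bound comes from this count. We reconnect at the first contact along a loop erasure, as in Fomin's identity \cite{F}, and then there is only one preimage. Averaging over all reconnections at once even gives an exact identity, Lemma~\ref{lem:identity}.

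That lemma combines several known ideas. Euler tours are encoded by last-exit forests \cite{AB}. Such tours have the same mean behavior as a random walk, as is known for rotor walks \cite{C}. A path decomposes into a heap of cycles \cite{V,W}. The triple point of a planar spanning forest is distributed as the Jacobian of two harmonic functions, compare \cite{K,KSh}. The form of the identity was suggested by Dykhne's duality for planar Hall conductors \cite{D}. Finally, we exclude a single infinite trajectory by a parity argument. Parity is used in a similar spirit in \cite{KS,CKST}.

\section{Proof of Theorem \ref{thm:log}}

Suppose that about $m$ strands cross a box of size $L$. Uncrossing will show that about $m^2$ pairs of them are interlaced. On the other hand, the mean number of interlaced pairs is controlled by the number of cycles around a single face. There are about $m$ such cycles per scale, so $m^2\lesssim m\log L$.

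Throughout, $p<1$ and constants may depend on $p$. A \textit{trail} is a path with no repeated edge. It begins and ends in the middle of an edge, so its vertices are those it passes through. The reversal of $e$ is $\bar e$, and the \textit{ray} from $e$ is $(e_t)_{t\ge0}$. We use two standard facts. First, after some trails have been explored, the states at unvisited vertices are still independent with law \eqref{eq:law}. Second, if $e$ is a uniform directed edge at the origin, the configuration seen from $e_t$ is stationary in $t$. This follows from mass transport, since $e\mapsto e_1$ is a bijection commuting with translations.

\subsection{The uncrossing map}
Let $F$ be a finite or one-sided infinite directed trail. Its loop erasure $\LE(F)$ starts with the first edge of $F$ and leaves each vertex by the last edge by which $F$ leaves it. One recovers $F$ by inserting closed trails, the \textit{erased loops}, at some vertices of $\LE(F)$, their \textit{roots}.

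\begin{lemma}\label{lem:uncross}
Let $F$ and $G$ be non-overlapping parts of trajectories, and suppose that $G$ meets $\LE(F)$. Let $v$ be the first vertex of $\LE(F)$ on $G$, and change the state at $v$.
\begin{enumerate}
\item[(a)] If $G$ is not a loop, we obtain two trails $F',G'$, where $F'$ starts as $F$ does. Then $v$ is the first vertex of $\LE(F')$ on $G'$.
\item[(b)] If $G$ is a loop, it becomes an erased loop of $F$ with root $v$, and $\LE(F)$ is unchanged. Conversely, any erased loop can be detached by a change at its root, and the root is then the first vertex of $\LE(F)$ on the detached loop.
\end{enumerate}
\end{lemma}

\begin{proof}
Each of $F,G$ visits $v$ once. The vertices of $\LE(F)$ before $v$ are visited neither by $G$ nor by the part of $F$ after $v$. So their last exits do not change and $G'$ avoids them, which proves (a). In (b), the later vertices of $\LE(F)$ are last visited after the inserted loop, so their last exits do not change either. The converse holds because an erased loop avoids the vertices of $\LE(F)$ before its root.
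\end{proof}

In each case $v$ can be recovered from the new configuration. If $G$ is directed, one of the two changes in (a) \textit{exchanges the tails} of $F$ and $G$, and this is an involution. We will repeatedly use that if a map from an event $E$ to an event $E'$ changes one vertex and is injective, then $\PP(E)\lesssim\PP(E')$.

\subsection{An identity for planar networks}
A \textit{network} is a finite graph embedded in a closed disc. Its vertices on the circle, the \textit{terminals}, have degree one, and its inner vertices have degree two or four. At each vertex of degree four, choose one of the three pairings independently and uniformly. The trajectories that join terminals are the \textit{strands}.

Divide the terminals into three nonempty arcs, and give them the \textit{colors} $(0,0)$, $(1,0)$, $(0,1)$ in counterclockwise order. Let $I$ be the number of pairs of strands whose endpoints interlace and carry all three colors.

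Orient the strands by fair coins and put them in a uniformly random order. Along each strand, erase simple cycles in the order in which they appear. We call these cycles, and the simple paths that remain, \textit{pieces}. Let $H$ be the directed graph formed by the strands. It divides the disc into faces. Let $f_0$ be the face along the circle between the second and third arcs, and let $M(f)$ be the number of pieces separating the face $f$ from $f_0$.

\begin{lemma}\label{lem:identity}
There is a random face $X$ such that
$$\E M(X)=\tfrac12\E I+\E J,$$
where $J$ is the number of strands joining the second and third arcs.
\end{lemma}

\begin{proof}
Run through the strands in order, and let $T$ consist of the last exit from each inner vertex of $H$. Following $T$ from $v$ leads to a terminal, whose color we call $\kappa(v)$. Terminals keep their own colors. Let $c(e)$ be the color at the end of the strand through $e$. Write $\wedge$ for the determinant of two vectors.

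\smallskip\noindent\textit{Step 1: averaging over reconnections.}
We claim that there is a function $u$ on the edges of $H$, depending only on $H$, such that
\begin{equation}\label{eq:means}
\E[\xi(e)\mid H]=u(e),\qquad \E[\xi(e)\wedge\xi(e')\mid H]=u(e)\wedge u(e')
\end{equation}
both for $\xi(e)=c(e)$ and for $\xi(e)=\kappa(\text{head of }e)$. Moreover, if $e$ enters an inner vertex, then $u(e)$ is the mean of $u$ over the edges leaving that vertex.

A \textit{rule} assigns to each edge entering an inner vertex an edge leaving it. Consider the rules that are bijective at every vertex, and those that are constant at every vertex. These two families have the same size. Identify a rule with its $0$--$1$ matrix $\Pi$, whose rows vanish at edges entering terminals. Let $\beta$ be the two-column matrix holding the color of the terminal at those edges, and zero elsewhere. Put
$$\Delta(\Pi)=\det\begin{pmatrix}1-\Pi&\beta\\ \delta_e&0\\ \delta_{e'}&0\end{pmatrix}.$$
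If the rule has a cycle, the rows along it sum to zero, so $\Delta(\Pi)=\det(1-\Pi)=0$. Otherwise $\det(1-\Pi)=1$, and $\Delta(\Pi)$ is the wedge of the colors reached from $e$ and $e'$.

At a vertex with entering edges $i_1,i_2$ and leaving edges $o_1,o_2$, the exterior product of the rows $i_1,i_2$ has mean
$$(\delta_{i_1}-\bar\delta)\wedge(\delta_{i_2}-\bar\delta),\qquad \bar\delta=\tfrac12(\delta_{o_1}+\delta_{o_2}),$$
in either family. So in either family the mean of $\Delta(\Pi)$ is $\Delta(P)$, where $P$ is the mean of $\Pi$. The same holds for $\det(1-\Pi)$, and for the determinant bordered by one row and one column. Thus the two families contain equally many acyclic rules, and a uniform acyclic rule from either satisfies \eqref{eq:means} with $u=(1-P)^{-1}\beta$.

The probability of a system of strands depends only on the vertices it visits. So given $H$ and the order of the starting terminals, the strands form a uniform acyclic bijective rule. They can be recovered from $T$, because the first of two visits to a vertex uses the exit not in $T$. By the equality of the counts, $T$ is a uniform acyclic constant rule. This proves the claim.

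\smallskip\noindent\textit{Step 2: the face $X$.}
Add to $H$ the arcs of the circle between consecutive terminals. Each color class of $\kappa$ is then connected. For a face $f$, let $a(f)$ be the sum of $\kappa(x)\wedge\kappa(y)$ over the steps $(x,y)$ of its counterclockwise boundary. This vanishes unless $f$ sees all three colors, and $\sum_fa(f)=1$. Two faces seeing all three colors would form a $K_{3,3}$ minor together with the outside of the disc and the three classes. Hence $a$ is the indicator of a single face $X$. Summing by parts, for any $\varphi$ with $\varphi(f_0)=0$,
\begin{equation}\label{eq:stokes}
\varphi(X)=\sum_{e=(x,y)\in H}\big(\varphi(\text{left of }e)-\varphi(\text{right of }e)\big)\,\kappa(x)\wedge\kappa(y).
\end{equation}
Since $H$ is balanced at inner vertices, there is a function $\psi$ on faces with $\psi(f_0)=0$ that increases by one from the right to the left of every edge of $H$. We compute $\E\psi(X)^2$ in two ways.

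\smallskip\noindent\textit{Step 3: interlaced pairs.}
Apply \eqref{eq:stokes} to $\psi^2$. The coefficient of $e$ is $2\psi_e$, where $\psi_e$ is the mean of $\psi$ on the two sides of $e$. Condition on $H$, use \eqref{eq:means}, and group the edges by their tails.

An inner vertex with one leaving edge contributes zero. One with two leaving edges $o_1,o_2$ contributes $(\psi_{o_1}-\psi_{o_2})\,u(o_2)\wedge u(o_1)$. This is zero if $o_1,o_2$ are opposite. If they are adjacent, label them so that $o_1$ is on the left. The contribution is then $\E[c(o_2)\wedge c(o_1)\mid H]$. This wedge vanishes unless two different strands pass through the vertex. In that case, exchanging their tails there preserves $H$, $c(o_1)$ and $c(o_2)$, and turns a touching into a crossing. So the inner vertices contribute in total
$$2\,\E\sum_{\{\gamma,\gamma'\}}i(\gamma,\gamma')\,c(\gamma)\wedge c(\gamma').$$
Here $i(\gamma,\gamma')$ is the signed number of times that $\gamma'$ crosses $\gamma$ from right to left, which is $\pm1$ for interlaced strands and $0$ otherwise. Average over the orientations. An interlaced pair with colors $k_1,\dots,k_4$ in counterclockwise order gives $\frac14(k_3-k_1)\wedge(k_4-k_2)$. This is $\frac14$ if all three colors occur and $0$ otherwise. The total is $\frac12\E I$.

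An edge $e$ leaving a terminal $x$ contributes $\E[2\psi_e\,\kappa(x)\wedge c(e)]$. The wedge is $\pm1$ for the strands counted by $J$ and $0$ for the others. The function $\psi$ is a sum over strands. The part of $2\psi_e$ due to the strand through $e$ is the same sign $\pm1$, and the other parts average to zero over the orientations. Therefore $\E\psi(X)^2=\frac12\E I+\E J$.

\smallskip\noindent\textit{Step 4: pieces.}
If a strand visits a vertex twice, its first exit belongs to the piece erased first, where the path counts as erased last. Call this piece the \textit{lower} one at that vertex. These relations generate a partial order in which every cycle lies below the path. Let $\mathcal H$ record the unoriented pieces, these relations, and the order of the strands. We claim that given $\mathcal H$, the orientations of the pieces are independent and uniform.

This is the usual cycle popping argument. Orient the pieces of one strand arbitrarily. Walk from the start of its path, taking the lower exit at a first visit and the upper exit at a second, and erase cycles as they appear. The current loop erasure follows the lowest exits not yet erased, and along such exits the piece can only stay the same or go down. So each erased cycle is a piece with nothing left below it. For the same reason the final loop erasure is the path, with nothing left below it. Thus every choice of orientations comes from exactly one system of strands with record $\mathcal H$. These systems visit the same vertices and so are equally likely.

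List the pieces strand by strand, in an order that depends only on $\mathcal H$ and puts lower pieces first. At each vertex, $T$ follows the last piece through it. Write $\psi=\sum_Q\psi_Q$ as a sum over pieces. By \eqref{eq:stokes},
$$\psi_Q(X)=\sum_{(x,y)\in Q}\kappa(x)\wedge\kappa(y).$$
Call a vertex of $Q$ covered if it is a terminal or lies on a later piece. The colors of covered vertices are determined by $\mathcal H$ and the orientations of later pieces. Any other vertex of $Q$ has the color of the next covered vertex, and can be dropped from the sum. So $\psi_Q(X)$ does not depend on the orientations of earlier pieces, and it changes sign when $Q$ is reversed. These variables are therefore orthogonal. Since $Q$ is simple, $\psi_Q(X)^2$ is the indicator that $Q$ separates $X$ from $f_0$. Hence $\E\psi(X)^2=\E M(X)$.
\end{proof}

For $p\ge2/3$ we can sample \eqref{eq:law} as follows. With probability $3(1-p)$ a vertex receives a uniform pairing. Otherwise it is \textit{frozen} as a uniformly chosen mirror, and we split it into two vertices of degree two. Given the frozen vertices and their states, the model in a rectangle is a network, with terminals at the midpoints of the edges leaving the rectangle. It remains a network if we condition on one strand and delete it.

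\subsection{Counting pieces}
We know nothing about the position of $X$, so we bound $M$ at all faces at once. Fix $L\ge2$ and set
$$m:=\max\Big(1,\max_{1\le k\le L}\E N(0,k)\Big).$$

\begin{lemma}\label{lem:pieces}
For $k\le L$ we have $\E\exp(cN(0,k)/m)\le2$. Moreover, let $R$ be a rectangle with sides between $L$ and $20L$. There is a function $M^*$ of the configuration, with $\E(M^*)^2\lesssim(m\log L)^2$, that bounds the number of pieces separating any two faces in $R$. The bound holds for every choice of frozen vertices and orientations.
\end{lemma}

\begin{proof}
For $K\le k/10$, cut the annulus defining $N(0,k)$ into $K$ concentric rings. Cover the middle curve of each ring by $O(K)$ boxes $B(x,k')$, with $k'=\lfloor k/(10K)\rfloor$. For each ring, $N(0,k)$ is at most the sum of the corresponding $N(x,k')$, and these $K$ sums are independent. Markov's inequality gives $\PP(N(0,k)>CKm)\le2^{-K}$. For larger $K$ this is trivial, since $N(0,k)\lesssim k$. The first claim follows.

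Next we show that at most $N(x,k)+N(x,2k)$ pieces meet both $B(x,k)$ and the complement of $B(x,4k)$. Along a strand, list the edges crossing the boundary of $B(x,k)$, $B(x,2k)$ or $B(x,4k)$. Divide this list into maximal runs on the same boundary. If there are $n$ runs, the strand contributes at least $n-1$ to $N(x,k)+N(x,2k)$. A piece as above has edges in three runs, and so determines a triangle in a convex $n$-gon. The pieces form a non-crossing partition of the time interval of the strand. Hence these triangles have disjoint interiors, and there are at most $n-2$ of them.

Every face contains a dual vertex. A piece $Q$ that separates two dual vertices of $R$ lies within distance $C\diam Q$ of one of them, say $z$. Let $\rho$ be its greatest distance from $z$, and let $C_1$ be a large constant. Only $O(1)$ pieces have $\rho<C_1$. Otherwise take a power of two $k\in(\rho/(2C_1),\rho/C_1]$, and a point $x\in k\Z^2$ within distance $k$ of the farthest vertex of $Q$. Then $2k\le L$, and $Q$ leaves $B(x,4k)$. So we may take
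$$M^*=C+2\max_z\sum_k\ \sum_{\substack{x\in k\Z^2\\ C_1k/2\le|x-z|\le3C_1k}}\big(N(x,k)+N(x,2k)\big),$$
where $k$ runs over the powers of two up to $L/2$.

For fixed $z$ there are $O(\log L)$ terms, and each box $B(x,4k)$ meets $O(1)$ of the others. The terms therefore split into $O(1)$ independent families. By H\"older's inequality their sum $\Sigma_z$ satisfies $\E\exp(c'\Sigma_z/m)\le L^C$. A union bound over the $O(L^2)$ choices of $z$ finishes the proof.
\end{proof}

\subsection{Counting interlaced pairs}
Disjoint strands are exactly independent. This forces many strands to touch, and uncrossing turns touching into interlacing.

\begin{lemma}\label{lem:pairs}
Suppose that $\E N(0,L)=m$. There is a rectangle $R$ as in Lemma~\ref{lem:pieces} such that
$$\E Y\ge cm^2-Cm.$$
Here $Y$ is the number of interlaced pairs in a family $\cC$, which consists either of the strands joining the bottom and top of $R$, or of all strands joining opposite sides of $R$.
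\end{lemma}

\begin{proof}
Let $\mu(\alpha)$ be the probability that the trail $\alpha$ is part of a trajectory. We first choose $R$ and $\cC$ so that the pairs of possible members of $\cC$ sharing a vertex have $\mu\otimes\mu$-mass at least $cm^2$.

Consider the trails crossing the strip $\Z\times[1,L]$ upwards with horizontal extent at most $4L$. Let $g$ be the mass of those starting in a given column. A crossing of the annulus contains a short crossing of one of four $L\times(4L+1)$ rectangles, so $gL\gtrsim m$.

Suppose that half of this mass has extent at most $L/2$. Let $R$ be an $L\times L$ square and take the second family. Its vertical crossings have mass at least $gL/4$. So do its horizontal crossings, and each of the former meets each of the latter.

Otherwise, let $\alpha$ have extent greater than $L/2$. It visits a column at distance at least $L/4$ from its start, and it meets its reflection $\tilde\alpha$ in that column. Every crossing that starts between $\alpha$ and $\tilde\alpha$ meets one of them. By symmetry, those meeting $\alpha$ have mass at least $gL/4$. Now sum over $\alpha$ starting in $L$ consecutive columns, and take the first family in a $20L\times L$ rectangle.

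Two vertex-disjoint trails are both strands with probability $\mu(\alpha)\mu(\alpha')$. Since $\E|\cC|^2\ge(\E|\cC|)^2$, it follows that
\begin{equation}\label{eq:touch}
\E\,\#\{(\gamma,\gamma')\in\cC^2:\ \gamma\text{ meets }\gamma'\}\ge cm^2 .
\end{equation}
Direct the strands of $\cC$ away from the bottom and left sides, and number them $\gamma_1,\gamma_2,\dots$ by their starting points along that arc. Let $d_i$ be the number of $k\ne i$ such that $\gamma_i$ meets $\LE(\gamma_k)$. If $\gamma_i$ meets $\gamma_j$ and $i<k<j$, then $\LE(\gamma_k)$ meets one of them. Thus $d_i+d_j\ge j-i-1$, and the count in \eqref{eq:touch} is $O(\sum_i(d_i+1))$.

Suppose that $\gamma_i$ meets $\LE(\gamma_k)$ and the two are not interlaced. They then join the same two sides. Exchanging their tails as in Lemma~\ref{lem:uncross} gives an interlaced pair in $\cC$, and this map is injective for fixed starting terminals. Hence $\E\sum_id_i\lesssim\E Y$. Finally $|\cC|$ is at most a constant plus a sum of $O(1)$ variables $N(x,k)$ with $k\le L$, so $\E|\cC|^2\lesssim m^2$. The lemma follows.
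\end{proof}

Now we complete the proof of Theorem~\ref{thm:log}. For \eqref{eq:log} it suffices to consider $L$ with $\E N(0,L)=m$ and $m$ large. Keep the numbering above. For any $D$, at most $D|\cC|$ pairs $i<j$ have $j-i\le D$. Taking for $D$ an integer close to a small multiple of $m$ gives
$$\E\,\#\{i<k<j:\ \gamma_i,\gamma_j\text{ interlaced}\}\ge D\,(\E Y-D\,\E|\cC|)\gtrsim m^3.$$
Fix the starting terminal $x$ of the middle strand. Condition on the frozen vertices and on the strand from $x$, and delete that strand. Give one color to the part of the starting arc before $x$, one to the part after $x$, and the third to all other terminals. Every pair $\gamma_i,\gamma_j$ above is counted by $I$ in this network, and there are none if a color is missing. By Lemmas~\ref{lem:identity} and~\ref{lem:pieces}, the conditional mean of $I$ is at most twice that of $M^*$. Summing over $x$,
$$m^3\lesssim\E\big[|\cC|\,M^*\big]\lesssim m^2\log L,$$
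which proves \eqref{eq:log}.

For \eqref{eq:disp} we may assume $k=\lfloor L/3\rfloor\ge2$. If the ray from an edge of $B(0,k)$ moves more than $L$ in $t$ steps, that edge is at most $t$ steps before the end of a segment counted by $N(0,k)$. There are $O(tN(0,k))$ such edges, and \eqref{eq:disp} follows by taking expectations. \qed

\begin{remark}\label{rem:range}
The assumption $p\ge2/3$ was used only to write \eqref{eq:law} as a mixture of uniform pairings and mirrors. For smaller $p$ one has to freeze crossings, and Step 2 of Lemma~\ref{lem:identity} fails. The next section applies to every $p\in(0,1)$. It shows that the number of infinite trajectories is never exactly one, and that it is zero whenever \eqref{eq:disp} holds.
\end{remark}

\section{Proof of Theorem \ref{thm:main}}
By ergodicity the number of infinite trajectories is almost surely constant. We first exclude that it is at least two, and then that it is one.

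\subsection{Several infinite trajectories}
If infinite trajectories meet each other, then a ray observed on a sparse random set of vertices is a non-backtracking random walk until it closes a cycle. By \eqref{eq:disp} this walk has little room. It must then close cycles at so many scales that the return probabilities sum to infinity.

\begin{lemma}\label{lem:several}
If \eqref{eq:disp} holds, there is at most one infinite trajectory.
\end{lemma}

\begin{proof}
Suppose not, and take a box met by two infinite trajectories. A finite loop touching an infinite trajectory can be absorbed into it by changing one vertex. After finitely many such changes every edge of the box is on an infinite trajectory, and two different ones share a vertex. So with probability $\theta>0$, none of the four rays from the origin returns to it.

Let $k$ be large, $n=2^k$ and $T=\lceil C_0\log k\rceil$, with $C_0$ a large constant. Let $S$ be an independent Bernoulli set of vertices of density $1/n$. Call $v\in S$ \textit{trivial} if some ray from $v$ returns to $v$ before meeting another point of $S$. The other two edges at $v$ are then connected whatever the state of $v$. Following the rays from the nontrivial points of $S$, through the trivial ones, defines a $4$-regular multigraph $\mathcal G$ on the nontrivial points. It is determined by $S$ and the states outside $S$. The \textit{length} of an edge of $\mathcal G$ is its number of lattice edges, including the loops at trivial points.

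Let $\E_0$ denote expectation given $0\in\mathcal G$. Given $0\in S$, this event has probability at least $\theta$. Each lattice edge belongs to at most one edge of $\mathcal G$, so by mass transport an edge at $0$ has mean length $O(n)$. Call an edge \textit{short} if its length is at most $T^2n$.

Consider the non-backtracking walk on $\mathcal G$ that starts along a uniform edge at $0$ and turns according to \eqref{eq:law}, independently at each step. Its kernel is doubly stochastic, so the environment seen from the walk is stationary. Until it first revisits a vertex, it has the law of a ray from $0$. For a path $\pi$, let $q(\pi)$ be the product of the turning probabilities at its inner vertices. Let $W(z)$ be the sum of $q$ over simple cycles from $z$ that consist of at most $4T$ edges, all short. We claim that
\begin{equation}\label{eq:W}
\E_0W(0)\gtrsim\frac1{Tk}.
\end{equation}

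We may assume that $T\,\E_0W(0)$ is small. In $2T$ steps, the walk uses an edge that is not short with probability $O(1/T)$, and it closes a cycle of short edges with probability $O(T\,\E_0W(0))$. Its total length has mean $O(Tn)$. So by \eqref{eq:disp}, with probability at least $1/2$ it is self-avoiding, uses only short edges, and stays in $B=B(0,C\sqrt{Tnk})$.

Let $g(y)$ be the sum of $q$ over self-avoiding paths from $0$ to $y$ with between $T$ and $2T$ edges, all short. Then $\E_0\sum_{y\in B}g(y)\gtrsim T$, while $\E_0|S\cap B|\lesssim Tk$. By Cauchy--Schwarz,
\begin{equation}\label{eq:CS}
\E_0\sum_yg(y)^2\gtrsim T/k .
\end{equation}
The left side is a sum over pairs $\pi,\pi'$ of paths with the same ends. Pairs with $\pi=\pi'$ contribute $O(e^{-cT})=O(k^{-2})$.

If $\pi\ne\pi'$, let $z$ be the first vertex of their longest common final segment, and let $z'$ be the last vertex of $\pi$ before $z$ that lies on $\pi'$. The two parts from $z'$ to $z$ form a simple cycle. Use mass transport to put $z$ at the origin. The common segment is weighted by $q^2$ and contributes $O(1)$. The cycle and the choice of $z'$ contribute $O(TW(0))$. The initial part of $\pi$, read backwards from $z'$, contributes $O(T)$. The initial part of $\pi'$ is then a self-avoiding path with given ends and contributes $O(1)$, since a walk can begin with at most one such path. So the left side of \eqref{eq:CS} is $O(k^{-2}+T^2\E_0W(0))$, which proves \eqref{eq:W}.

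Let $\tau$ be the first time that a ray from $0$ returns to $0$. If the ray follows a cycle counted by $W(0)$, then $\tau\le4T^3n$. Also the ray meets $S$ before time $\tau$, because $0$ is nontrivial. Hence \eqref{eq:W} gives
$$\frac1{k\log k}\lesssim\E\big[\min(\tau2^{-k},1);\ \tau\le4T^32^k\big].$$
Divide by $\log\log k$ and sum over large $k$. The left side diverges. On the right, fix $\tau<\infty$. The terms with $2^k\ge\tau$ have sum at most $2$. There are $O(\log\log k)$ other nonzero terms, all with $k\asymp\log\tau$. So the right side is bounded, a contradiction.
\end{proof}

\subsection{A single infinite trajectory: parity}
From now on suppose that there is exactly one infinite trajectory. We will show that it has a locally determined orientation, which a shift by one lattice unit reverses. Planarity prescribes the orientation of certain excursions in a way that such a shift preserves, so these excursions cannot occur. In the last subsection we show that they do occur.

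Call an edge \textit{open} if it is on the infinite trajectory. The \textit{past} of $e$ is the ray from $\bar e$, and $\eta(e)$ is the loop erasure of the ray from $e$. Let $\delta(s)$ be the probability that $e$ lies on a finite loop of length at least $s$, so that $\delta(s)\to0$. Then
\begin{equation}\label{eq:spine}
\PP\big(e\text{ is open and }\eta(e_s)\text{ meets the past of }e\big)\lesssim\delta(s).
\end{equation}
Indeed, apply Lemma~\ref{lem:uncross}(a) to the ray from $e_s$ and the past of $e$, choosing the state that closes a loop through $e$. Afterwards $F'$ runs from $e_s$ to $e$ and $G'$ is the unique infinite trajectory, so the map is injective. By \eqref{eq:spine} and stationarity, for every open $e$ the path $\eta(e)$ meets the past of $e$ only finitely often.

\begin{lemma}\label{lem:orient}
There is a measurable function $o(e)$, equal to $\pm1$ on open edges and $0$ on the others, such that $o(e_1)=o(e)=-o(\bar e)$. Translating the configuration and $e$ by a unit vector changes the sign of $o(e)$.
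\end{lemma}

\begin{proof}
Fix an open edge $e$ and a face $f$. We claim that only finitely many finite trajectories, and finitely many erased loops of the rays from $e$ and $\bar e$, wind around $f$. A closed trail that winds around $f$ and avoids a large box containing $e$ and $f$ must meet both $\eta(e)$ and $\eta(\bar e)$ outside that box. For an erased loop this is impossible once the box is large enough.

For finite trajectories, let $E_s$ be the event that $e$ is open and its past meets $\eta(e)$ after the $s$-th vertex. Then $\PP(E_s)\to0$. Suppose that $E_s$ fails, and that a finite trajectory meets $\eta(\bar e)$ and also meets $\eta(e)$ after its $s$-th vertex. Attach one such trajectory to the past by Lemma~\ref{lem:uncross}(b). Now $E_s$ holds, and the attached loop is the only erased loop of the past responsible for this. The map is injective, so the event considered has probability $O(\PP(E_s))$. The claim follows.

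For $i\le j$, let $\chi_{ij}(f)$ be the checkerboard sign of $f$ times $(-1)^\nu$. Here $\nu$ is the total winding number around $f$ of all finite trajectories and all erased loops of the rays from $\bar e_i$ and $e_j$. The function $\chi_{ij}$ changes sign exactly across the path formed by $\eta(\bar e_i)$, the edges $e_i,\dots,e_j$, and $\eta(e_j)$. The two ends of this path are eventually simple and disjoint. So $\chi_{ij}$ is eventually constant along the left side of $\eta(e_j)$, and it has the same value far along the right side of $\eta(\bar e_i)$.

This value does not depend on $j$. Indeed, the erased loops of the ray from $e_j$ avoid a fixed final part of $\eta(\bar e_i)$, so they do not wind around the faces adjacent to that part. Likewise the value does not depend on $i$. Call it $o(e)$. It is constant along the trajectory, and reversal exchanges left and right. A unit translation changes the checkerboard sign and preserves winding numbers.
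\end{proof}

For open $e$, let $\zeta(e)$ be the last edge of $\eta(e)$ whose tail is on the past of $e$. Choose approximations $o_r(e)$ and $\zeta_r(e)$ that depend only on the states within distance $r$ of the edge $e$, and whose error probabilities tend to zero as $r\to\infty$. We take $\zeta_r(e)$ within distance $r$ of $e$, and we let $o_r$ transform like $o$ under reversal and translation.

Let $e$ be a uniform directed edge at the origin and let $t$ be large. Let $K$ be the vertex set of the trail $e_0,\dots,e_t$, and put $w=\diam K$. Let $U$ be the set of vertices within distance $r+1$ of the edges $e$ and $e_t$. Let $\cF$ record this trail and the states in $K\cup U$. Given $\cF$, the other states are independent with law \eqref{eq:law}.

A \textit{seed} is a uniform directed edge in $B(0,10w)$, and several seeds are chosen independently. Fix $\beta>0$. A seed $y$ is \textit{far} if $w\ge\sqrt t/2$ and $\dist(y,K)\ge\beta w$. The first condition is automatic when $e$ is open. An event is \textit{negligible} if its probability tends to zero when $t\to\infty$ and then $r\to\infty$, for every fixed $\beta$ and every fixed number of seeds.

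Far seeds behave like typical edges. If the events $E(y)$ are translation covariant and have probability at most $\varepsilon$, then
\begin{equation}\label{eq:typical}
\PP(y\text{ is far},\ E(y))\le C_\beta\sqrt\varepsilon .
\end{equation}
To see this, fix $y$ at the origin and let $Z$ be the sum of $w^{-2}$ over all directed edges $e$ of the lattice for which $y$ is a possible far seed. By mass transport it suffices to bound $\E[Z;E(y)]$, and also $\E Z\lesssim1$. The part $Z_j$ of $Z$ with $2^j\le w<2^{j+1}$ is bounded. It depends only on the states at distances between $\beta2^{j-1}$ and $C2^j$ from the origin. So $Z_j$ and $Z_{j'}$ are independent when $|j-j'|>C_\beta$. Hence $\E Z^2\le C_\beta$, and \eqref{eq:typical} follows by Cauchy--Schwarz.

Call a configuration \textit{faithful} if $o=o_r$ at $e$ and at all far seeds. By \eqref{eq:typical}, being unfaithful is negligible.

The edges that have one end in $K$ and lie in the outer face of the subgraph induced by $K$ will be called \textit{boundary edges}. They have a natural cyclic order. Put $a=\zeta_r(\bar e)$ and $b=\zeta_r(e_t)$, which are $\cF$-measurable. If $e$ is open then, outside a negligible event, $a$ and $b$ are the last edges of $\eta(\bar e)$ and $\eta(e_t)$ with tail in $K$. In particular they are boundary edges.

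Let $\iota=(1,0)$ and
$$S=(K\cup U)\cup\big((K\cup U)-\iota\big).$$
The \textit{excursion} $\Gamma(y)$ is the union of the rays from $y$ and $\bar y$, each stopped on reaching $S$. It is \textit{regular} if they reach distinct vertices of $S$, both at distance more than $r+5$ from $e$ and $e_t$. If a regular excursion ends at $v\notin K$, then $v+\iota\in K$. Appending the edge $[v,v+\iota]$ at each such end gives a trail $\Gamma^0$. We call $\Gamma$ \textit{separating} if it is regular and the end edges of $\Gamma^0$ are boundary edges that interlace with $a,b$.

\begin{lemma}\label{lem:separate}
The following event is negligible: $e$ is open, $y$ is far, $\Gamma(y)$ is finite with both ends at distance more than $r+5$ from $e$ and $e_t$, and $\Gamma(y)$ is not separating.
\end{lemma}

\begin{proof}
\textit{Step 1: the orientation forced by planarity.}
Suppose that $y$ is far and $o_r(y)=o_r(e)\ne0$. Suppose also that the rays from $y$ and $\bar y$ first reach $K\cup U$ in $K\setminus U$, through edges $h^+$ and $h^-$. We show that outside a negligible event,
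\begin{equation}\label{eq:rule}
h^\pm\text{ are boundary edges, and }\{a,h^+\}\text{ does not interlace }\{b,h^-\}.
\end{equation}
We may assume faithfulness, so that $y=e_u$ with $u>t$ or $u<0$. The two cases are exchanged by reversing the trajectory, so take $u>t$. Choose $s=s(r)\to\infty$ so that the ray from an open edge is unlikely to be within distance $r+2$ of its start at any time from $s$ on. Let $F$ and $G$ be the rays from $y_s$ and $\bar y$, stopped on reaching $K\cup U$. Outside a negligible event the following hold.

(i) The path $\eta(y_s)$ avoids the past of $y$, and $\eta(\bar e)$ avoids the ray from $e_t$. This follows from \eqref{eq:spine}, \eqref{eq:typical} and stationarity.

(ii) The path $\LE(F)$ avoids $G$. Otherwise exchange their tails. This reverses a part of the infinite trajectory that contains $y$ and not $e$. It changes neither $\cF$ nor, by the choice of $s$, the value of $o_r(y)$. The map is injective for fixed $y$, and its image is unfaithful.

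(iii) The path $\eta(e_t)$ contains an edge of $G$. Otherwise $G$ lies in one erased loop of the ray from $e_t$. Detaching it by Lemma~\ref{lem:uncross}(b) preserves $K$ and leaves $y$ on a finite loop of length at least $\beta w/2$. This is negligible by \eqref{eq:typical}.

We may also assume that $b$ comes fewer than $r$ steps after $e_t$, and hence before the edges of $G$. Let $A^-$ be the union of $G$ and the part of $\eta(e_t)$ from $b$ to the edge in (iii). Let $A^+$ be the union of $\LE(F)$, $\eta(y_s)$, the part of $\eta(\bar e)$ after $a$, and a remote path joining the last two. Both sets are connected and avoid $K$. They are disjoint by (i) and (ii), and because the vertices of $A^-$ taken from $\eta(e_t)$ are last visited before time $u$. The set $A^+$ is attached to $K$ by $a,h^+$, and $A^-$ by $b,h^-$. Both lie in the outer face, since $A^+$ is unbounded and is joined to $A^-$ through $y$. This gives \eqref{eq:rule}.

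\smallskip\noindent\textit{Step 2: the shift.}
Condition on $\cF$ with $o_r(e)\ne0$. Until they reach $S$, the two rays evolve as in an unconditioned environment. If they end at the same vertex, then in such an environment they close up into a long loop with probability bounded below. So this case is negligible, and we may assume that $\Gamma=\Gamma(y)$ is regular. Since it is long, we may also assume that $o_r(y)\ne0$. Reversing $y$ if necessary, take $o_r(y)=o_r(e)$.

Let $\Gamma^1$ be $\Gamma+\iota$, extended by the edge $[v+\iota,v]$ at each end with $v+\iota\notin K$. Both $\Gamma^0$ and $\Gamma^1$ avoid $K\cup U$ and end in $K\setminus U$. We compare their end edges. Let $[x,v]$ be an end edge of $\Gamma$, so that $x,x+\iota\notin K$. If it is horizontal, then $\Gamma^0$ and $\Gamma^1$ have the same end edge. If it is vertical, consider the square with corners $x,x+\iota,v,v+\iota$. Passing from $\Gamma^0$ to $\Gamma^1$ moves the end edge
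\begin{itemize}
\item from the left side to the right side, if $v,v+\iota\in K$;
\item from the left side to $[v,v+\iota]$, if only $v\in K$;
\item from $[v,v+\iota]$ to the right side, if only $v+\iota\in K$.
\end{itemize}
In each case a boundary edge moves to a neighbor in the cyclic order. None of these moves is the reverse of another, and they take place away from $a$ and $b$. So the cyclic order of $a$, $b$ and the two end edges is the same for $\Gamma^0$ and $\Gamma^1$.

Together with $\Gamma$ and $\Gamma^0$, specify the states within distance $r$ of $y$. Together with $\Gamma^1$, specify their translate by $\iota$. Each of the two new patterns determines the original one, and has conditional probability at least a constant times as large, since at most two more states are prescribed. In the second pattern $o_r(y+\iota)=-o_r(e)$, so the roles of $h^+$ and $h^-$ are exchanged. If $\Gamma$ is not separating, one of the two patterns therefore violates \eqref{eq:rule}. Apart from a fraction $O(1/w)$ of the seeds, $y+\iota$ is a far seed for the parameter $\beta/2$. Summing over patterns, the lemma follows from Step 1.
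\end{proof}

\subsection{A single infinite trajectory: the contradiction}
Separating excursions are linearly ordered, in the following sense.

\begin{lemma}\label{lem:star}
Fix $\cF$ and three separating excursions, possibly from different configurations. For $i=1,2,3$, let $\sigma_i$ be a connected part of the $i$-th one that contains both its end edges. Then for some $i$, the other two parts do not lie in one component of $\Z^2\setminus(S\cup\sigma_i)$.
\end{lemma}

\begin{proof}
We may assume that the three parts are disjoint outside $S$. Each contains a simple path between its end edges, which we extend to $K$ as above. Two extensions may share their last edge, but then they can be perturbed to be disjoint. We obtain three disjoint cross-cuts of the outer face, a disc on the sphere, each separating $a$ from $b$. One of them separates the other two.
\end{proof}

Now we complete the proof of Theorem~\ref{thm:main} by contradicting Lemma~\ref{lem:star}. Let $\theta=\PP(e\text{ is open})>0$. There are two cases.

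\medskip\noindent\textit{Case 1: given that $e$ is open, the variables $w/\sqrt t$ are tight.}
We find three small excursions that are accessible from infinity. Put $L=\sqrt t$ and $\lambda=1/200$, and choose $A$ with $\PP(e\text{ open},\,w\le AL)\ge\theta/2$. Condition on $\cF$ with $L/2\le w\le AL$. Say that $K$ has height $w$, the horizontal case being identical. Choose three horizontal bands of height $\lambda L$ crossed by $K$, at distance at least $3\lambda L$ from each other and from $e,e_t$.

Let $\varepsilon$ be small and $\ell=\lfloor\varepsilon L\rfloor$. By tightness there is $\alpha>0$, independent of $\varepsilon$, such that with probability at least $\theta/2$ a ray is open and moves less than $\ell/10$ in $t'=\lfloor\alpha\ell^2\rfloor$ steps. Cut a band into strips of height $\ell$, and let $z$ be a rightmost point of $S$ in a strip. To the right of $z$, the strip contains a square of side about $\ell/2$ with a corner at $z$.

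Consider the first $t'$ steps of the four rays from $z$ in an unconditioned environment. By rotation symmetry, those rays that move less than $\ell/10$ have on average at least $c\ell^2$ edges in this square. A fixed fraction of these edges are at distance at least $c'\ell$ from the sides of the square, and we call all such edges within $\ell/10$ of $z$ \textit{candidates}. Candidates are far seeds for a suitable $\beta=\beta(\varepsilon)$. Call a candidate \textit{early} if its ray reaches $S$ within $t'$ steps, having moved at most $\ell/5$. Reversing the rays from $z$ shows that each strip contains on average at least $c_1\ell^2$ early candidates, with $c_1$ independent of $\varepsilon$.

If $y$ is early and $\diam\Gamma(y)\ge\lambda L$, then the ray from $\bar y$ moves $\lambda L/4$ before reaching $S$. By tightness and $\delta(s)\to0$, it is unlikely to do so in fewer than $\alpha'L^2$ steps. For small $\alpha'$ independent of $\varepsilon$, this removes on average at most $c_1\ell^2/2$ candidates per strip. In the remaining cases $\Gamma(y)$ has at least $\alpha'L^2$ edges in $B(0,2AL)$. There are $O(A^2/\alpha')$ such excursions, and each contains at most $2t'$ early candidates.

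A band has at least $\lambda/(2\varepsilon)$ strips. So for small $\varepsilon$, each band contains on average at least $\ell^2$ candidates with $\diam\Gamma(y)<\lambda L$. This is a fixed fraction of all seeds. By Lemma~\ref{lem:separate}, for some value of $\cF$ each of the three bands admits such an excursion that is separating. The horizontal half-line to the right of its seed avoids $S$ and the other two excursions. Joining these half-lines far to the right contradicts Lemma~\ref{lem:star}.

\medskip\noindent\textit{Case 2: the variables are not tight.}
We find one excursion that touches many others. There are $c_0>0$ and a sequence $t\to\infty$ along which $\PP(e\text{ open},\,w\ge A_t\sqrt t)\ge c_0$, with $A_t\to\infty$. Let $w^*$ be a median of $w$ on this event. Condition on $\cF$ with $o_r(e)\neq0$ and $A_t\sqrt t\le w\le w^*$. This has probability at least $c_0/3$ for large $r$.

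We use the following fact. If two lattice paths have displacements $d,d'$, then at least $|d\wedge d'|$ translates of one meet the other. Indeed, modulo $d\Z+d'\Z$ they become closed curves on a torus with intersection number $\pm1$, so every residue class contains such a translation.

Call a seed \textit{early} if it is at distance at least $w/5$ from $K$ and its ray reaches $S$ within $t$ steps. We claim that this has conditional probability at least $c$. With probability at least $c_0/2$, the first $t$ steps of an unconditioned ray from the origin reach a point $d$ with $|d|=\lfloor w/2\rfloor$. Let $\mathsf R$ be the rotation by $\pi/2$, and let $z\in K$ be extreme in the direction $-(d+\mathsf Rd)$. Follow the ray backwards from $d$, and a path in $K$ from $z$, until each has moved $\lfloor w/100\rfloor$. For the ray or for its rotation by $\mathsf R$, the two displacements have wedge of order $w^2$. So at least $cw^2$ of its translates meet $K$. They start within $w/50$ of $z-d$ or of $z-\mathsf Rd$, and hence at distance at least $w/5$ from $K$. The claim follows by rotation invariance.

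Take $\beta=1/6$ and seeds $y_0,y_1,\dots,y_n$. Call $y_i$, for $i\ge1$, \textit{linked} if it is early, $y_0$ is far, and $\Gamma(y_0)$ meets the stopped ray from $y_i$. Condition on the stopped ray from an early $y_i$. Until it meets this ray or $S$, the ray from $y_0$ is unconditioned. Apply the fact above to the initial parts of the two rays that move $\lfloor w/100\rfloor$, again using a rotation. This shows that $y_i$ is linked with probability at least $c$, where $c$ does not depend on $n$ or $r$. For large $n$, the event that $e$ is open and at least $12$ seeds are linked is therefore not negligible.

We discard some negligible parts of this event. An excursion contains at most $2t=o(w^2)$ early seeds. At most two excursions are infinite, and $O(r^2)$ end within distance $r+5$ of $e$ or $e_t$. So we may assume that the linked seeds lie on distinct excursions, which are separating by Lemma~\ref{lem:separate}. We may also assume that $y_0$ is at distance more than $r$ from the stopped rays of the early seeds, since these have at most $nt$ vertices. Then $y_0$ and the linked seeds have trajectories of length at least $r$. By \eqref{eq:typical} we may assume that they are open and that the configuration is faithful.

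List their excursions in order along the infinite trajectory. Choose three linked ones that are not first or last in the list, not equal or adjacent to $\Gamma(y_0)$, and not adjacent to each other. Renumber them $\Gamma(y_1),\Gamma(y_2),\Gamma(y_3)$. Let $\sigma_i$ be the union of the loop erasures of the two stopped rays forming $\Gamma(y_i)$.

Suppose that $\sigma_i$ meets $\Gamma(y_j)$ for some $j\in\{0,1,2,3\}\setminus\{i\}$. Exchange the tails of the two rays concerned, at the vertex $v$ given by Lemma~\ref{lem:uncross}. The part of the infinite trajectory between its two visits to $v$ is either detached or reversed. By our choice there is a listed seed other than $y_i,y_j$ inside this part, and another outside it. So $o$ changes at one of these two seeds at least. The vertex $v$ is determined by the configuration and the two rays, so it is negligible that $v$ is within distance $r$ of another seed. Hence $o_r$ does not change at these two seeds, and the new configuration is unfaithful. The map preserves $\cF$, and it is injective for fixed seeds and a fixed choice of rays. So this event is negligible too.

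We are left with configurations in which, for each $i$, the other two parts $\sigma_j,\sigma_k$ are connected by $\Gamma(y_j)\cup\Gamma(y_0)\cup\Gamma(y_k)$, which avoids $S\cup\sigma_i$. This contradicts Lemma~\ref{lem:star}.

\medskip
Thus the number of infinite trajectories is not one. By Theorem~\ref{thm:log} and Lemma~\ref{lem:several} it is at most one, which proves Theorem~\ref{thm:main}. \qed

\begin{thebibliography}{99}
\bibitem{AB} T. van Aardenne-Ehrenfest and N. G. de Bruijn, \textit{Circuits and trees in oriented linear graphs}, Simon Stevin 28 (1951).
\bibitem{BT} L. A. Bunimovich and S. E. Troubetzkoy, \textit{Recurrence properties of Lorentz lattice gas cellular automata}, J. Stat. Phys. 67 (1992).
\bibitem{C} S. H. Chan, \textit{Rotor walks on transient graphs and the wired spanning forest}, arXiv:1809.09790.
\bibitem{CKST} N. Curien, G. Kozma, V. Sidoravicius and L. Tournier, \textit{Uniqueness of the infinite noodle}, arXiv:1701.01083.
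\bibitem{DH} R. Drogin and F. Hern\'andez, \textit{Exponential localization of spatial random permutations in one dimension}, arXiv:2603.01242.
\bibitem{D} A. M. Dykhne, \textit{Anomalous plasma resistance in a strong magnetic field}, Sov. Phys. JETP 32 (1971).
\bibitem{EGH} D. Elboim, A. Gloria and F. Hern\'andez, \textit{Diffusivity of the Lorentz mirror walk in high dimensions}, arXiv:2505.01341.
\bibitem{F} S. Fomin, \textit{Loop-erased walks and total positivity}, Trans. Amer. Math. Soc. 353 (2001).
\bibitem{G} G. Grimmett, \textit{Percolation}, second edition, Springer, 1999.
\bibitem{GH} J. Gu and Q. Hao, \textit{Boundary transmission and excursion geometry in the Lorentz mirror model: a numerical study}, arXiv:2609.14949.
\bibitem{K} R. Kenyon, \textit{Long-range properties of spanning trees}, J. Math. Phys. 41 (2000).
\bibitem{KSh} R. Kenyon and S. Sheffield, \textit{Dimers, tilings and trees}, J. Combin. Theory Ser. B 92 (2004).
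\bibitem{KS} G. Kozma and V. Sidoravicius, \textit{Lower bound for the escape probability in the Lorentz mirror model on $\Z^2$}, arXiv:1311.7437.
\bibitem{KrS} A. S. Kraemer and D. P. Sanders, \textit{Zero density of open paths in the Lorentz mirror model for arbitrary mirror probability}, arXiv:1406.4796.
\bibitem{Li} L. Li, \textit{Polynomial bound for the localization length of the Lorentz mirror model on the 1D cylinder}, arXiv:2010.05900.
\bibitem{Li2} L. Li, \textit{On the Manhattan pinball problem}, Electron. Commun. Probab. 26 (2021).
\bibitem{NSSO} A. Nahum, P. Serna, A. M. Somoza and M. Ortu\~no, \textit{Loop models with crossings}, arXiv:1303.2342.
\bibitem{Q} A. N. Quas, \textit{Infinite paths in a Lorentz lattice gas model}, Probab. Theory Related Fields 114 (1999).
\bibitem{RC} Th. W. Ruijgrok and E. G. D. Cohen, \textit{Deterministic lattice gas models}, Phys. Lett. A 133 (1988).
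\bibitem{R} K. Ryan, \textit{The Manhattan and Lorentz mirror models: a result on the cylinder with low density of mirrors}, J. Stat. Phys. 185 (2021).
\bibitem{V} G. X. Viennot, \textit{Heaps of pieces, I: basic definitions and combinatorial lemmas}, Lecture Notes in Math. 1234, Springer, 1986.
\bibitem{W} D. B. Wilson, \textit{Generating random spanning trees more quickly than the cover time}, Proc. 28th ACM STOC, 1996.
\bibitem{Z} M. P. W. Zerner, \textit{Infinite light rays and infinite clusters with infinitely many pivots}, arXiv:2610.12460.
\end{thebibliography}
\end{document}
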